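\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
\newcommand{\id}{{\rm id}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\KK}{\mathbb K}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\bB}{\mathbf B}
\newcommand{\ot}{\otimes}

\newenvironment{bew}{\noindent Proof:}{\hfill$\Box$\medskip}
\newtheorem{de}{Definition}
\newtheorem{satz}{Proposition}
\newtheorem{lemma}[satz]{Lemma}
\newtheorem{kor}[satz]{Corollary}
\newtheorem{theo}[satz]{Theorem}
\begin{document}

\title{The finite dimensional representations of reflection equation algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the irreducible operator valued solutions of the reflection
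equation, with finite dimensional boundary space and invertible constant term,
for all quantum groups of finite and affine type. Each of them is the K-matrix
of a quantum symmetric pair, evaluated in a simple module of the coideal
subalgebra. The subalgebra and the module can be recovered from the solution.
As an application we describe the tensor representations of the braid group
of Coxeter type B.
\end{abstract}

\section{Introduction}

The braid group of Coxeter type B arises from Artin's braid group by adjoining
a generator $\sigma_0$ which commutes with $\sigma_i$ for $i\geq2$ and satisfies
\[\sigma_1\sigma_0\sigma_1\sigma_0=\sigma_0\sigma_1\sigma_0\sigma_1 .\]
Its elements are braids which may wind around a fixed axis.
Let $V$ be a module over a quantum group $U$, so that Artin's group acts on
$V^{\ot n}$ through the R-matrix. To extend this action one attaches a vector
space $M$ to the axis and lets $\sigma_0$ act by an invertible operator $K$ on
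$M\ot V$. The relation above becomes the reflection equation
\begin{equation}\label{cre}
R_{21}K_2R_{12}K_1=K_1R_{21}K_2R_{12}.
\end{equation}
With spectral parameters it is the integrability condition of Cherednik and
Sklyanin \cite{Ch,Sk} for a boundary whose space of internal states is $M$.
If the entries of $K$ are read as generators, (\ref{cre}) defines the
reflection equation algebra, and a solution is a module $M$ over this algebra.

H\"aring-Oldenburg \cite{HO} used one scalar solution ($\dim M=1$), due to
tom Dieck, to represent his Birman-Wenzl algebra of type B, and he asked for the
categorical structure behind it (see also \cite{tDHO}). A general source of
such structures is now known. The coideal subalgebras $B\subset U$ of Letzter
and Kolb \cite{Le,Ko1}, extended to generalized Satake diagrams in \cite{RV2},
have universal K-matrices \cite{BW,BK,AV1,AV2}, and every $B$-module yields an
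operator valued solution \cite{Ko2,AV3}.

Less is known about the converse. Scalar solutions in the vector representation
of type A were listed in \cite{Mu,RV1}. Regelskis and Vlaar \cite{RV2}
conjectured that in each finite type the scalar solutions in the vector
representation come from generalized Satake diagrams. For operator valued
solutions, the closest work we know is that of De Commer and Moore \cite{DM} on
$\ast$-representations in the case of ${\rm GL}_N$.

In this paper we prove the converse for boundary spaces of any finite
dimension. {\em Every finite dimensional irreducible solution has the form
\[K=(\rho\ot\id)(L^+K_BL^-),\]
where $B$ is the coideal subalgebra of a generalized Satake diagram, $K_B$ is its
scalar K-matrix, $L^\pm$ are the L-operators of $U$, and $\rho$ is a simple
$B$-module. The pair $(B,\rho)$ is unique up to isomorphism.}
This holds for every nontrivial $V$ in finite type. With spectral parameter it
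holds for every nontrivial simple $V$ in every affine type. No unitarity, weight
decomposition of $M$ or classical limit is assumed.
Thus the finite dimensional simple modules of a reflection equation algebra are
exactly those of an explicit list of coideal subalgebras.

We work at generic $q$, and we do not list the simple modules of each $B$.
In the affine case we require that $K(0)$ be invertible in some gradation. All
solutions of the displayed form have this property. The triangular solutions of
the six vertex model do not, and such singular solutions are not treated here.

The paper is arranged as follows. Section \ref{prelsec} collects known facts. In
section \ref{defsec} we attach to a solution a comodule algebra
$\cB\subset\End(M)\ot U$, and section \ref{leadsec} provides generators for it.
For $\dim M>1$ this algebra comes with no character and no embedding into $U$.
Producing them is the main task. In section \ref{satsec} we read off a diagram
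from the Gauss decomposition of $K$, and in section \ref{relsec} we identify $\cB$
with the corresponding coideal subalgebra. Finite dimensionality of $M$ enters
by excluding three kinds of subalgebras: a quantum torus, a $q$-Weyl algebra with
a nilpotent generator, and an oscillator extension of $U_q(sl_2)$.
These exclusions give precisely the axioms of a generalized Satake diagram.
The main theorem is stated and proved in section \ref{mainsec}.
Section \ref{appsec} contains applications.

\section{Preliminaries: Quantum groups and symmetric pairs}\label{prelsec}

The ground field $k$ is the algebraic closure of $\mathbb C(q)$, with a fixed
system of rational powers of $q$. Let $(a_{ij})_{i,j\in I}$ be an indecomposable
Cartan matrix of finite or affine type. The root lattice $Q$ carries the form
$(\alpha_i,\alpha_j)=d_ia_{ij}$, and $q_i:=q^{d_i}$. Elements of
$Q^+=\sum\mathbb N\alpha_i$ are called {\em degrees}, and $\gamma\leq\beta$ means
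$\beta-\gamma\in Q^+$.

Let $P$ be the quotient of $Q\ot\mathbb Q$ by the radical of the form. Its
elements are called {\em weights}. The form is positive definite on $P$, and the
simple roots have distinct nonzero images. In affine type the radical is spanned
by a vector all of whose coefficients are positive. Hence two degrees with the
same image in $P$ are comparable. If $J\subset I$ is of finite type, the
$\alpha_j$, $j\in J$, remain independent in $P$. A subscript $J$ refers to the
subobject with generators indexed by $J$.

The quantum group $U$ has generators $E_i,F_i$ and $t_\lambda$, $\lambda\in P$,
with the usual relations \cite{Lu}. In affine type it is the quantum loop
algebra. Put $t_i:=t_{\alpha_i}$, $x_i^+:=E_it_i^{-1}$ and $x_i^-:=F_i$. Then
\begin{eqnarray}
\Delta(x_i^\pm)&=&x_i^\pm\ot t_i^{-1}+1\ot x_i^\pm,\qquad
\Delta(t_\lambda)=t_\lambda\ot t_\lambda,\\
x_i^+x_i^--q_i^2x_i^-x_i^+&=&g_i(1-t_i^{-2}),\qquad
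g_i:=q_i^2/(q_i-q_i^{-1}).\label{sl2}
\end{eqnarray}
Let $N^\pm=\bigoplus_{\beta\in Q^+}N^\pm_\beta$ be generated by the $x_i^\pm$, and
let $U^0$ be spanned by the $t_\lambda$. We write $U^\pm:=N^\pm U^0$ for the Borel
subalgebras. Then $U=\bigoplus_\beta N^\mp_\beta\ot U^\pm$. For $x\in N^\pm_\beta$,
\begin{equation}\label{cop}
\Delta(x)\in\sum_{\gamma\leq\beta}N^\pm_{\beta-\gamma}\ot N^\pm_\gamma t_{\gamma-\beta},
\end{equation}
with extreme terms $x\ot t_{-\beta}$ and $1\ot x$. The {\em derivatives} of $x$ are
the elements $(\id\ot f)\Delta(x)$, where the functional $f$ is supported in a
single degree $\gamma\neq0$.

Modules over $U$ are finite dimensional, and $t_\lambda$ acts on the weight space
$V_\mu$ by $q^{(\lambda,\mu)}$. A module is {\em nontrivial} if it has a nonzero
weight. Its weights then span $P$, and no $x_i^\pm$ acts as zero.
The next lemma is standard. We write $\ad$ for the left adjoint action.

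\begin{lemma}\label{levelone}
Let $J\subset I$ be of finite type and $0\neq x\in N^\pm_\beta$ with
$\beta\notin Q_J^+$. Assume that all derivatives of $x$ lie in $N_J^\pm$.
Then $\beta\in\alpha_l+Q_J^+$ for some $l\notin J$, and $xt_\beta$ lies in
$\ad(U_J)(x_l^\pm t_l)$, the simple $U_J$-module with extreme weight
$\pm\alpha_l$. The element $x$ is nonzero on every nontrivial $U$-module.
Distinct degrees in $\bigcup_{l\notin J}(\alpha_l+Q_J^+)$ have distinct images in $P$.
\end{lemma}
\begin{bew}
We drop the signs and use the nondegenerate form on $N$ for which product and
coproduct are adjoint \cite[1.2]{Lu}. Let $\partial_j$ be the derivative
with $\gamma=\alpha_j$. Some $\partial_lx$ is nonzero. Hence
$\beta\in\alpha_l+Q_J^+$, $l\notin J$, and $\partial_jx=0$ for $j\in J$.

The elements with these properties span the graded dual of the image of
$N_Jx_l$ in $N/\sum_{j\in J}Nx_j$. In this quotient $x_j^{1-a_{jl}}x_l=0$ by the Serre
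relations. So their span is at most as large as the simple module in question.
It contains $\ad(U_J)(x_lt_l)$ with the Cartan factors removed, because the
$\partial_j$ kill the $q$-commutators which span the latter. Thus the two agree.

The kernel of a nontrivial representation meets this simple module in a
submodule not containing $x_lt_l$, hence in zero. Finally, a difference of two
degrees as in the last claim has a zero coefficient or two coefficients of
opposite sign.
\end{bew}

The universal R-matrix is $R=\kappa\sum_\beta\Theta_\beta$. Here $\kappa$ acts on
$W_\mu\ot W'_\nu$ by $q^{(\mu,\nu)}$, and
$\Theta_\beta\in N^-_\beta\ot N^+_\beta t_\beta$, with $\Theta_0=1$ and
$\Theta_{\alpha_i}=(q_i-q_i^{-1})F_i\ot E_i$. It satisfies
\begin{equation}\label{quasi}
R\Delta=\Delta^{\rm op}R,\qquad(\Delta\ot\id)R=R_{13}R_{23},\qquad
(\id\ot\Delta)R=R_{13}R_{12}.
\end{equation}

Fix a {\em gradation}, that is, an additive map $\ell:Q\to\mathbb Z$ with all
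$\ell(\alpha_i)\geq0$. We require $\ell\neq0$ in affine type and $\ell=0$ in finite
type. The set $I_0:=\{i\mid\ell(\alpha_i)=0\}$ is of finite type. A degree is
determined by its image in $P$ and its value under $\ell$. On the module $W(z)$
the generator $x_i^\pm$ acts as $z^{\pm\ell(\alpha_i)}x_i^\pm$. The action of $R$ on
$W\ot W'(z)$ is a power series $R(z)$.

\begin{de}\label{satdef}
A generalized Satake diagram consists of a subset $X\subset I$ of finite type, with
longest Weyl group element $w_X$, and a diagram automorphism $\tau$ with
$\tau^2=1$, such that
\begin{enumerate}
\item $\alpha_{\tau j}=-w_X\alpha_j$ for $j\in X$,
\item no node $i=\tau i\notin X$ lies in a component of $X\cup\{i\}$ of type $A_2$.
\end{enumerate}
It is compatible with $\ell$ if $X\subset I_0$ and $\ell\tau=\ell$.
\end{de}

Every diagram is compatible with some gradation. Let $\ft\subset P$ be the fixed
space of the involution $\theta=-w_X\tau$. Let $B^0$ be the span of the
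$t_\lambda$, $\lambda\in\ft$, and put $B^+:=N_X^+B^0$. For $l\notin X$ the vector
$E^X_l:=T_{w_X}(E_l)$ spans the highest weight space of $\ad(U_X)(E_l)$; here
$T_{w_X}$ is Lusztig's automorphism as in \cite{Ko1}. Given nonzero scalars
$c_i=c_{\tau i}$, the algebra $B=B(X,\tau,c)$ is generated by $B^+$ and
\[B_i:=F_i\quad(i\in X),\qquad B_i:=F_i+c_iE^X_{\tau i}t_i^{-1}\quad(i\notin X).\]
It is a right coideal, since
\begin{equation}\label{bcop}
\Delta(B_i)-B_i\ot t_i^{-1}\in B^+\ot U .
\end{equation}
We need two published results. They are stated for the Kac-Moody form of $U$ and
pass to ours.

{\em Presentation} (\cite[Theorem 7.1]{Ko1}; see \cite{RV2,KY} for generalized
diagrams). One has $B\cap U^+=B^+$. Let $S_{ij}$ be the quantum Serre polynomial,
of degree $\lambda_{ij}=(1-a_{ij})\alpha_i+\alpha_j$. The defining relations of $B$ are
the multiplication of the $t_\lambda$, their commutation rules with the other
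generators, and
\begin{eqnarray}
S_{ij}(x_i^+,x_j^+)&=&0\qquad(i\neq j\mbox{ in }X),\label{r1}\\
E_jB_i-B_iE_j&=&\delta_{ij}(t_j-t_j^{-1})/(q_j-q_j^{-1})\qquad(j\in X,\ i\in I),\label{r2}\\
S_{ij}(B_i,B_j)&=&C_{ij}\qquad(i\neq j\mbox{ in }I).\label{r3}
\end{eqnarray}
Here $C_{ij}$ is a combination of words in $B_i,B_j$ of degree $<\lambda_{ij}$ with
coefficients in $B^+$. Equations (\ref{bcop})--(\ref{r2}) hold without the second
condition of definition \ref{satdef}.

{\em Quasi K-matrix} \cite{AV1}. There is a series $\Upsilon=\sum\Upsilon_\beta$,
with $\Upsilon_0=1$ and $\Upsilon_\beta\in N^+_\beta t_\beta$, such that
\begin{equation}\label{kb}
K_B:=S\Upsilon\quad\mbox{satisfies}\quad K_Bb=\psi(b)K_B\quad(b\in B).
\end{equation}
The operator $S$ is a braid group operator for $w_X$ times a diagonal operator, so it
maps $V_\mu$ onto $V_{w_X\mu}$. The automorphism $\psi$ has the form
$E_i\mapsto a_iF_{\tau i}$, $F_i\mapsto a_i^{-1}E_{\tau i}$,
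$t_\lambda\mapsto t_{-\tau\lambda}$. Let $V_B$ be the pullback of $V$ along $\psi$.
For a compatible gradation, $K_B$ is a $B$-linear power series
$V(z)\to V_B(1/z)$ with invertible constant term. In finite type it satisfies
(\ref{cre}).

\section{The definition of the boundary algebra}\label{defsec}

From now on $V$ is a fixed nontrivial module, which is simple in affine type.
The {\em coefficients} of a matrix power series are the Taylor coefficients of
its entries with respect to weight bases.

\begin{de}
A solution consists of a finite dimensional space $M\neq0$, a nontrivial module
$V'$ and a series $K(z)\in\Hom(M\ot V,M\ot V')[[z]]$ such that $K(0)$ is invertible and
\begin{equation}\label{re}
R_{21}(z/y)K_2(z)R_{12}(yz)K_1(y)=K_1(y)R_{21}(yz)K_2(z)R_{12}(z/y)
\end{equation}
as maps $M\ot V\ot V\to M\ot V'\ot V'$. In finite type $K$ is constant.
The solution is irreducible if its coefficients generate $\End(M)$.
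It is equivalent to $(g\ot Z)K(g^{-1}\ot1)$, for any linear isomorphism $g$ and any
invertible $Z\in\Hom_U(V',V'')[[z]]$.
\end{de}

The case $V'=V$ is Sklyanin's equation. There the normalization of $R$ cancels,
so that one may use the usual trigonometric R-matrix. Allowing other $V'$ includes
the transposed and twisted equations.

Until the end of section \ref{relsec} we fix an irreducible solution. Put
$\cU:=\End(M)\ot U$, define $\cU^\pm$ and $\cU^0$ in the same way, and identify $U$
with $1\ot U$. The algebra $\cU$ is a right $U$-comodule algebra under
$\delta:=\id\ot\Delta$. It acts on $M$ by $\rho:=\id\ot\varepsilon$.
We write $b_W$ for the action of $b\in\cU$ on $M\ot W$.

\begin{de}
The boundary algebra $\cB$ is the largest subcomodule of $\cU$ whose elements
satisfy $K(z)b_{V(z)}=b_{V'(1/z)}K(z)$. We put $\cB^\pm:=\cB\cap\cU^\pm$ and
$\cB^0:=\cB\cap\cU^0$.
\end{de}

Equivalently, $\cB$ is the equalizer of the two algebra maps obtained from $\delta$
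by applying $b\mapsto b_{V(z)}$ and $b\mapsto K^{-1}b_{V'(1/z)}K$ to the first
factor. In particular it is a subalgebra.

To find elements of $\cB$ we use Sklyanin's dressing \cite{Sk}, as was done for
scalar solutions in \cite{DMac,KS}. Let $L^-$ be $R$ with its second factor acting on
$V(z)$, and let $L^+$ be $R_{21}$ with its second factor acting on $V'(1/z)$.
The coefficients of $L^\pm$ lie in $U^\pm$. Put
\[\KK:=L^+KL^-\in(\cU\ot\Hom(V,V'))[[z]].\]

\begin{lemma}\label{dress}
The coefficients of $\KK^{\pm1}$ lie in $\cB$. Moreover,
\begin{eqnarray}
\delta(\KK)&=&L^+\KK L^-,\label{kcop}\\
\KK\,\delta(b)&=&\delta(b)\,\KK\qquad(b\in\cB).\label{kint}
\end{eqnarray}
In (\ref{kcop}) the coefficients of $L^\pm$ stand in the new tensor factor $U$.
In (\ref{kint}) this factor acts on $V(z)$ and $V'(1/z)$, respectively.
\end{lemma}
\begin{bew}
Equation (\ref{kcop}) follows from (\ref{quasi}). It shows that the coefficients of
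$\KK$ span a subcomodule. Equation (\ref{re}) says that $K(y)$ intertwines each of them.
Two algebra maps which agree on $\KK$ also agree on $\KK^{-1}$. For (\ref{kint}), move
$\delta(b)$ through the three factors of $\KK$. The factor $L^-$ reverses the
coproduct, $K$ then intertwines because $\delta(b)\in\cB\ot U$, and $L^+$ reverses the
coproduct again.
\end{bew}

\begin{lemma}\label{torus}
There is a $\mathbb Q$-subspace $\ft\subset P$ such that $\cB^0$ has a basis
$\bt_\lambda=a_\lambda\ot t_\lambda$, $\lambda\in\ft$, with
$\bt_\lambda\bt_\mu=\bt_{\lambda+\mu}$.
\end{lemma}
\begin{bew}
As a subcomodule, $\cB^0$ is spanned by elements $a\ot t_\lambda$. Such an element lies
in $\cB$ if and only if $am=q^{(\lambda,\mu-\nu)}ma$ for every coefficient $m$ of every
block $V_\mu\to V'_\nu$ of $K$. By irreducibility a nonzero $a$ is invertible and
unique up to a scalar. The weights $\lambda$ for which it exists form a group $\ft$.

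Conjugation by $a$ is diagonalizable on $\End(M)$, with eigenvalues $q^s$,
$s\in\mathbb Q$. Replacing each $q^s$ by $q^{rs}$ gives another automorphism, which is
again inner. Thus $r\lambda\in\ft$ for all rational $r$.

The $a_\lambda$ commute up to scalars. By taking determinants we see that these
scalars form a bicharacter of $\ft$ with values in a finite group. It is trivial
because $\ft$ is divisible. Finally, an abelian extension by the divisible group
$k^\times$ splits.
\end{bew}

We may still multiply the $\bt_\lambda$ by a character of $\ft$. Conjugation by the
$\bt_\lambda$ decomposes $\cU$ and $\cB$ into eigenspaces with eigenvalues
$q^{(\lambda,\omega)}$. We call $\omega\in P/\ft^\perp$ the {\em $\ft$-weight}.
Let $\theta$ be the orthogonal involution of $P$ with fixed space $\ft$.

An element $r\in\cU$ with $\delta(r)=r\ot t_\eta$ equals $\rho(r)\ot t_\eta$. So for
$r\in\cB$ of $\ft$-weight $\omega$ the lemma gives
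\begin{equation}\label{semi}
r\neq0,\quad\delta(r)=r\ot t_\eta\quad\Longrightarrow\quad
\eta\in\ft,\quad r\in k^\times\bt_\eta,\quad\omega\perp\ft .
\end{equation}

\section{Leading terms in $\cB$}\label{leadsec}

We first show that $\cB$ is large. The argument uses Hopf modules, in the manner of
the freeness theorems for comodule algebras \cite{Skr}.

\begin{satz}\label{gens}
Let $\cD\subset\cB$ be a subcomodule algebra which contains $\cB^0$ and the
coefficients of $\KK^{\pm1}$. For every $i\in I$ it contains elements
\[b_i^-\in x_i^-+\cU^+,\qquad b_i^+\in x_i^++\cU^- .\]
For any such choice, $\cD$ is generated by $\cD^+:=\cD\cap\cU^+$ and the $b_i^-$.
\end{satz}
\begin{bew}
The matrix $(L^-)^{-1}=\KK^{-1}L^+K$ has a nonzero multiple of some $F_it_\mu$ among
its coefficients. Thus $F_i\in\cD\,\cU^+$ for all $i$. Since
$\cU^+F_i\subset F_i\,\cU^++\cU^+$, the space $\cD\,\cU^+$ is a right ideal. Hence
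\begin{equation}\label{iwasawa}\cU=\cD\,\cU^+ .\end{equation}

Fix $i$. Order $Q^+$ by height and then lexicographically, so that $\alpha_i$ is the
first nonzero degree. Use the decomposition $\cU=\bigoplus N^-_\beta\ot\cU^+$.
Let $\Lambda_\beta$ be the space of $\beta$-components of those $b\in\cD$ which have no
later component. It is a right $\cD^+$-module. For such $b$ we compute $\delta(b)$
by (\ref{cop}). The terms whose second factor has degree $\beta$ show that
$\Lambda_\beta\subset N^-_\beta\ot\cD^+$. The terms whose first factor has degree
$\beta$ show that $\Lambda_\beta$ is stable under the coaction on $\cD^+$.

Now $\cD^+$ is simple under right multiplication and coaction together. Indeed,
$U^+$ is pointed, so by (\ref{semi}) a nonzero subcomodule contains a unit
$\bt_\eta$. An endomorphism for both structures sends $1$ to a coinvariant and is
therefore a scalar. It follows that $\Lambda_\beta=H_\beta\ot\cD^+$ for a subspace
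$H_\beta\subset N^-_\beta$.

Lift $H_\beta$ to $\widehat H_\beta\subset\cD$. Induction along the order gives
$\cD=\sum\widehat H_\beta\cD^+$. So the last component of any nonzero element of
$\cD\,\cU^+$ lies in some $H_\beta\ot\cU^+$. By (\ref{iwasawa}) we get
$H_\beta=N^-_\beta$. The case $\beta=\alpha_i$ gives $b_i^-$. Words in the $b_j^-$ may
then be used as lifts, which proves the last claim. For $b_i^+$ exchange the signs
and start from $L^+=\KK(L^-)^{-1}K^{-1}$.
\end{bew}

We say that $\End(M)\ot N^\pm_\beta t_\lambda$ has degree $\beta$ and {\em type}
$\lambda-\beta\in P$. Type is an algebra grading of $\cU^\pm$. It is the grading
given by the coaction of $U^0$, so $\cB^\pm$ is a graded subalgebra. We call an element
{\em homogeneous} if it has a single type and a single $\ft$-weight. Define
\[C^\pm_\beta:=\{x\in N^\pm_\beta\mid x+y\in\cB^\pm\mbox{ for some $y\in\cU^\pm$ with
all degrees }<\beta\}.\]
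The lift $x+y$ can be chosen homogeneous. The sum $C^\pm$ of these spaces is a
subalgebra of $N^\pm$.

\begin{lemma}\label{top}
Let $y\in\cU^\pm\setminus\cU^0$ be homogeneous of type $\eta$ and $\ft$-weight $\omega$.
Assume that
\begin{equation}\label{prim}\delta(y)-y\ot t_\eta\in\cB^\pm\ot U,\end{equation}
which holds in particular if $y\in\cB^\pm$. Then $y$ has a greatest degree $\beta$.
Its component in this degree is $x\,\bt_{\beta+\eta}$ with $x\in N^\pm_\beta$.
All derivatives of $x$ lie in $C^\pm$, and
\begin{equation}\label{topdeg}
\beta+\eta\in\ft,\qquad\pm\beta-\omega\perp\ft .
\end{equation}
\end{lemma}
\begin{bew}
Let $\beta$ be a maximal degree of $y$. Apply functionals supported in degree $\beta$ to
the second factor of (\ref{prim}). This shows that the $\beta$-component of $y$ lies in
$N^\pm_\beta\cB^0$. Homogeneity gives the stated form and (\ref{topdeg}). These
conditions determine the image of $\beta$ in $P$. So two maximal degrees are
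comparable, hence equal. A functional supported in degree $\gamma\neq0$ produces an
element of $\cB^\pm$ with all degrees $\leq\beta-\gamma$. Its component in degree
$\beta-\gamma$ is a derivative of $x$ times $\bt_{\beta+\eta}$, and every derivative
arises in this way.
\end{bew}

We call $x$ the {\em leading term} of $y$. By the lemma, $C^\pm$ is closed under
derivatives, and $\cB^\pm$ is spanned over $\cB^0$ by lifts of elements of $C^\pm$.

The lemma also applies to the generators $b_i^\mp=x_i^\mp+y$ of $\cB$. The element
\[\delta(b_i^\mp)-b_i^\mp\ot t_i^{-1}-1\ot x_i^\mp=\delta(y)-y\ot t_i^{-1}\]
lies in $\cB^\pm\ot U$. So the components of $y$ of type other than $-\alpha_i$ lie in
$\cB^\pm$ and may be dropped. We shall always take $y$ homogeneous of type $-\alpha_i$
and $\ft$-weight $\mp\alpha_i$. If $y\notin\cU^0$, then (\ref{topdeg}) says that its
leading degree satisfies
\begin{equation}\label{betai}\beta=-\theta\alpha_i\quad\mbox{in }P.\end{equation}

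\section{The Satake diagram of a solution}\label{satsec}

The involution $\theta$ describes the Bruhat cell of $K(0)$. For ${\rm GL}_N$ a
similar role is played by the shapes of \cite{DM}.

\begin{lemma}\label{gauss}
Choose a total order on the vector space $P$ in which $\alpha_j$ is positive for all
$j\in I_0$. Then $K(0)=n'Dn$ with invertible factors. The maps $n^{\pm1}$ do not lower
the weight in $V$, the maps $(n')^{\pm1}$ do not raise the weight in $V'$, and $D$ maps
$M\ot V_\mu$ onto $M\ot V'_{\theta\mu}$.
\end{lemma}
\begin{bew}
Take weight bases of $V$ and $V'$ with non-increasing weights $\mu_1,\mu_2,\ldots$ and
$\nu_1,\nu_2,\ldots$. By lemma \ref{dress} the invertible matrix $G=\KK(0)$ over $\cB$
has two properties:
\begin{enumerate}
\item $G_{rs}$ has $\ft$-weight $\mu_s-\nu_r$.
\item $\delta(G)=A(G\ot1)A'$, where $A$ is lower and $A'$ is upper triangular over
$\cB\ot U$, with diagonal entries $1\ot t_{\nu_r}$ and $1\ot t_{\mu_s}$.
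\end{enumerate}
Both persist when $G$ is multiplied on the left by a lower, or on the right by an
upper, unitriangular matrix over $\cB$ with entries of the matching $\ft$-weights.

Let $p=G_{r1}$ be the first nonzero entry of the first column. Then
$\delta(p)=p\ot t_{\mu_1+\nu_r}$. By (\ref{semi}) it is a unit, $\mu_1+\nu_r\in\ft$, and
$\mu_1-\nu_r\perp\ft$. This means $\nu_r=\theta\mu_1$. Use $p$ to clear its row and
column. The first column of the equation in 2 then gives $A_{r'r}=0$ for $r'\neq r$.
Therefore the matrix obtained by deleting row $r$ and column $1$ has the same two
properties. Continue by induction, and apply $\rho$ at the end.
\end{bew}

\begin{lemma}\label{poles}
Let $y\in\cU^\pm$ be as in lemma \ref{top}. Assume that its leading term
$x\in N^\pm_\beta$ is nonzero on $V$ and on $V'$.
\begin{enumerate}
\item If $x_i^\mp+y\in\cB$, then $\ell(\beta)=\ell(\alpha_i)$.
\item If $y\in\cB$, then $\ell(\beta)=0$, and $\theta\beta$ is a nonnegative
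combination of the $\alpha_j$, $j\in I_0$.
\end{enumerate}
\end{lemma}
\begin{bew}
Let $y\in\cU^-$; for the other sign exchange $V$ and $V'$. Since $K^{\pm1}$ are power
series, an element of $\cB$ has the same pole order at $z=0$ on $M\ot V(z)$ and on
$M\ot V'(1/z)$. In the first case these orders are $\ell(\beta)$ and $\ell(\alpha_i)$.
In the second they are $\ell(\beta)$ and $0$.

In the second case the action of $y$ is thus independent of $z$, and lemma
\ref{gauss} gives
\[D\,(n\,y_Vn^{-1})\,D^{-1}=(n')^{-1}y_{V'}\,n' .\]
The right side does not raise weights. The part of $n\,y_Vn^{-1}$ which shifts weights by
$-\beta$ is conjugate to $x_V$, so it is nonzero. Hence $\theta\beta$ is positive in every
order admitted in lemma \ref{gauss}. A vector outside the cone spanned by the
$\alpha_j$, $j\in I_0$, is negative in some such order.
\end{bew}

\begin{satz}\label{diagram}
Put $X:=\{i\in I_0\mid\theta\alpha_i=\alpha_i\}$. Then $C^\pm=N_X^\pm$. There is a
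diagram automorphism $\tau$ with $\tau^2=1$, $\ell\tau=\ell$ and $\theta=-w_X\tau$.
For $i\notin X$ one can choose $b_i^-$ so that the leading term of $b_i^--F_i$ is a
nonzero multiple of $E^X_{\tau i}t_{-\beta_i}$, where $\beta_i=w_X\alpha_{\tau i}$.
\end{satz}
\begin{bew}
Let $X^\pm:=\{i\mid x_i^\pm\in C^\pm\}$. Steps 1 to 4 hold with the signs exchanged as well.

{\em Step 1:} $C^-\subset N^-_{I_0}$. Otherwise take $0\neq x\in C^-_\beta$ with
$\beta\notin Q^+_{I_0}$ minimal. By lemma \ref{levelone} it is nonzero on $V$ and $V'$.
Lemma \ref{poles} gives $\ell(\beta)=0$, a contradiction.

{\em Step 2.} Let $i\notin X^-$. Then $y=b_i^--F_i$ does not lie in $\cU^0$. Choose $b_i^-$
so that the leading degree $\beta_i$ of $y$ is minimal. The leading term is then not in
$C^+$, for otherwise we could subtract an element of $\cB^+$. Its derivatives are in
$C^+$, and $\theta\alpha_i=-\beta_i$ by (\ref{betai}).
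If $i\in I_0$, then $\beta_i\in Q^+_{I_0}$. For if not, lemmas \ref{levelone} and
\ref{poles} would give $\ell(\beta_i)=\ell(\alpha_i)=0$, which is absurd. In particular
$i\notin X$.

{\em Step 3.} Let $i\in X^-$. Then $i\in I_0$, and $\cB$ contains a homogeneous element
$f=F_i+m\ot t_i^{-1}$. By lemma \ref{poles}, $\theta\alpha_i$ is a nonnegative combination
of the $\alpha_j$, $j\in I_0$. So $\alpha_i$ is not orthogonal to $\ft$. Thus $\rho(f)$
has nonzero $\ft$-weight and is nilpotent.

Put $b=b_i^+$. From (\ref{sl2}) and $x_i^+t_i^{-1}=q_i^2t_i^{-1}x_i^+$ we get
\begin{equation}\label{weyl}bf-q_i^2fb=g_i(1-u),\end{equation}
where $u\in\cB^-$ has type $-2\alpha_i$ and $\ft$-weight zero. If $u$ were zero, then
\[bf^s-q_i^{2s}f^sb=g_i(1+q_i^2+\cdots+q_i^{2s-2})f^{s-1}\]
for all $s\geq1$, and $\rho(f)$ could not be nilpotent. So $u\neq0$. Its greatest degree
$\beta$, possibly zero, lies in $Q^+_{I_0}$ and equals $\alpha_i-\theta\alpha_i$ by
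(\ref{topdeg}). Both terms of $\alpha_i=\beta+\theta\alpha_i$ are nonnegative
combinations of independent simple roots. As $\theta$ is an isometry, we conclude that
\begin{equation}\label{uval}
\theta\alpha_i=\alpha_i,\qquad u\in k^\times\bt_{-2\alpha_i}.
\end{equation}
Together with step 2 this proves $X^-=X=X^+$.

{\em Step 4:} $C^-=N_X^-$. Otherwise take $0\neq x\in C^-_\beta$ with
$\beta\notin Q_X^+$ minimal. By lemma \ref{levelone} and step 1 we have
$\beta=\alpha_l+\gamma$ with $l\in I_0\setminus X$ and $\gamma\in Q_X^+$. By lemma
\ref{poles}, $\theta\beta=\gamma-\beta_l$ has nonnegative coefficients. Hence
$\beta_l\in Q^+_X$. But then $\alpha_l=-\theta\beta_l=-\beta_l$, which is impossible.

{\em Step 5.} Let $i\notin X$. Lemma \ref{levelone} with $J=X$ now applies to the leading
term from step 2. Thus $\beta_i=\alpha_l+\gamma$ is a weight of $\ad(U_X)(E_l)$ for some
$l\notin X$. Put $\tau i:=l$. Applying $-\theta$ gives $\beta_l=\alpha_i+\gamma$ in $P$,
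and by the last claim of lemma \ref{levelone} also in $Q$. So $\tau l=i$.

No weight of a simple module is longer than an extreme weight. Therefore
\[|\alpha_i|=|\beta_i|\leq|\alpha_l|=|\beta_l|\leq|\alpha_i|,\]
and $\beta_i$ is extreme. It is dominant for $X$, because
$(\beta_i,\alpha_j)=-(\alpha_i,\alpha_j)\geq0$ for $j\in X$. Hence
$\beta_i=w_X\alpha_{\tau i}$, and the leading term is as claimed.

Define $\tau$ on $X$ by $-w_X$. Then $\alpha_{\tau i}=-w_X\theta\alpha_i$ for all $i\in I$.
So $\tau$ preserves the Cartan matrix. Lemma \ref{poles} gives $\ell\tau=\ell$.
\end{bew}

\section{Relation to quantum symmetric pairs}\label{relsec}

We now derive the relations of $\cB$ from its coaction. This adapts the method by
which Letzter and Kolb found the relations of $B$.

\begin{satz}\label{iso}
The pair $(X,\tau)$ is a generalized Satake diagram compatible with $\ell$. For suitable
$c$ there is an isomorphism of $U$-comodule algebras $\varphi:B(X,\tau,c)\to\cB$.
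\end{satz}
\begin{bew}
{\em Normalization.} For $j\in X$ let $\bx_j^\pm=x_j^\pm+m_j^\pm\ot t_j^{-1}$ be
homogeneous lifts in $\cB$. They satisfy
$\delta(\bx_j^\pm)=\bx_j^\pm\ot t_j^{-1}+1\ot x_j^\pm$. By (\ref{weyl}) and (\ref{uval}) we
can rescale the $\bt_\lambda$ so that $\bx_j^\pm$ and $\bt_{\alpha_j}$ satisfy (\ref{sl2}).

For $i\notin X$ write the leading term of $b_i^--F_i$ as $c_iE^X_{\tau i}t_{-\beta_i}$.
Multiplying the $\bt_\lambda$ by a character $\zeta$ which is trivial on the span of
the $\alpha_j$, $j\in X$, divides $c_i$ by $\zeta(\alpha_{\tau i}-\alpha_i)$. These
differences, one for each two-element orbit outside $X$, are independent modulo that
span. So we can arrange $c_i=c_{\tau i}$. Let $B_i\in U$ be the elements with these
parameters.

{\em The relations (\ref{r1}).} Put $r=S_{ij}(\bx_i^+,\bx_j^+)$. Then
$\delta(r)-r\ot t_{-\lambda_{ij}}$ is a sum of terms $w\ot u_w$, where $w$ runs over the
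words of degree $<\lambda_{ij}$. The elements $u_w\in U$ depend only on the coaction
formulas. The same expansion therefore holds in $U$. There the left side vanishes and
the words are linearly independent. So all $u_w$ vanish, and
$\delta(r)=r\ot t_{-\lambda_{ij}}$. The $\ft$-weight of $r$ is $\lambda_{ij}$, which is
nonzero in $P$ since $(\lambda_{ij},\alpha_i)>0$. It cannot lie in both $\ft$ and
$\ft^\perp$, so $r=0$ by (\ref{semi}). We obtain a comodule algebra map
$\varphi:B^+\to\cB^+$. It is onto because $C^+=N_X^+$.

{\em The generators.} Write $\Delta(B_i)-B_i\ot t_i^{-1}=\sum u_a\ot v_a$ with
$u_a\in B^+$. We claim that there is $\bB_i\in\cB$ of $\ft$-weight $-\alpha_i$ with
\begin{equation}\label{bbcop}
\delta(\bB_i)=\bB_i\ot t_i^{-1}+\sum\varphi(u_a)\ot v_a .
\end{equation}
For $i\in X$ take $\bx_i^-$. For $i\notin X$, coassociativity shows that
$\widetilde B_i:=\sum\rho\varphi(u_a)\ot v_a\in\cU$ satisfies (\ref{bbcop}). The elements
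$\widetilde B_i-F_i$ and $b_i^--F_i$ have the same leading term. So
$y=b_i^--\widetilde B_i$ satisfies (\ref{prim}) and has only degrees $<\beta_i$.
If $y\notin\cU^0$, its leading degree has the same image in $P$ as $\beta_i$. By lemma
\ref{levelone} this degree lies in $Q_X^+$, and the leading term can be removed by
subtracting an element of $\cB^+$ from $b_i^-$. After finitely many steps
$y\in\End(M)\ot t_i^{-1}$. Then $\bB_i:=b_i^-$ satisfies (\ref{bbcop}).

{\em The relations (\ref{r2}).} For $i=j$ they hold by the normalization. For $i\neq j$ put
$r=[\varphi(E_j),\bB_i]$. Then $\delta(r)-r\ot t_i^{-1}$ is the image under
$\varphi\ot\id$ of an element of $B^+\ot U$. This element vanishes, because (\ref{r2})
holds in $U$. If $r$ were nonzero, (\ref{semi}) would give $\alpha_i\in\ft$ and
$\alpha_j-\alpha_i\perp\ft$, hence $\alpha_i=\alpha_j$. So $r=0$.

At this point every product of generators can be written in terms of monomials
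$w\,\varphi(u)$, where $w$ is a word in the $\bB_i$ and $u$ runs over a basis of $B^+$.
The rewriting rules are the same as in $U$. For $w$ of degree $<\lambda_{ij}$ the
corresponding monomials in $U$ are independent, as one sees from their highest terms
in the $F_i$. The argument used for (\ref{r1}) therefore proves the following.
\begin{quote}
$(\ast)$ Let $C$ be a combination of such monomials, of $\ft$-weight $-\lambda_{ij}$.
If $S_{ij}(B_i,B_j)-C\in k\,t_{-\lambda_{ij}}$ in $U$, then the corresponding expression
vanishes in $\cB$.
\end{quote}

{\em The second condition of definition \ref{satdef}.} Suppose that $\{i,j\}$ is a
component of $X\cup\{i\}$ of type $A_2$, with $i=\tau i\notin X$. Put $v=q_i$. Then
$B_i=F_i+aEt_i^{-1}$, where $a\neq0$ and $E=E_jE_i-v^{-1}E_iE_j$. From
$[E,F_i]=v^{-1}E_jt_i$ and $[E,F_j]=-E_it_j^{-1}$ one computes
\[S_{ij}(B_i,F_j)=a(v-v^{-1})\,\Omega-a\,\frac{v+v^{-1}}{v-v^{-1}}\,t_i^{-2}t_j^{-1},\qquad
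\Omega=F_jE_j+\frac{vt_j+v^{-1}t_j^{-1}}{(v-v^{-1})^2}.\]
The elements $\varphi(E_j)$, $\bB_j$ and $\bt_{\alpha_j}$ make $M$ a module over
$U_v(sl_2)$. Put $\bB'=\bB_i\bB_j-v\bB_j\bB_i$. By $(\ast)$ we have on $M$
\[\bB_i\bB'-v^{-1}\bB'\bB_i=a(v-v^{-1})\,\Omega .\]
Multiply by $\bt_{\alpha_j}^{-1}$ and take the trace. The left side gives zero, since
$\bt_{\alpha_j}^{-1}\bB_i=v^{-1}\bB_i\bt_{\alpha_j}^{-1}$. On a simple $U_v(sl_2)$-module of
dimension $s$ and of either sign type, $t_j^{-1}\Omega$ has trace
$(v^{2s}-v^{-2s})/(v-v^{-1})^3$. A nonempty sum of such terms is not zero. This is a
contradiction, so $(X,\tau)$ is a generalized Satake diagram.

{\em Conclusion.} The presentation of $B$ is now available, and (\ref{r3}) holds in $\cB$ by
$(\ast)$. So $\varphi$ extends to a comodule algebra map $B\to\cB$. It is onto by
proposition \ref{gens}. A nonzero kernel would be a right coideal and would contain
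some $t_\lambda\in B$, which is a unit of $B$. Hence $\varphi$ is bijective.
\end{bew}

\section{The structure theorem}\label{mainsec}

Let $B=B(X,\tau,c)$ run through the algebras whose generalized Satake diagram is
compatible with $\ell$. With $K_B:V(z)\to V_B(1/z)$ as in (\ref{kb}), put
$\KK_B:=L^+K_BL^-$.

\begin{theo}\label{main}
Let $U$ be of finite or affine type. Let $V$ be a nontrivial module, simple in affine type.
\begin{enumerate}
\item The coefficients of $\KK_B$ lie in $B$. For every finite dimensional simple
$B$-module $(M,\rho)$, the series $K_{B,M}:=(\rho\ot\id)\KK_B$ is an irreducible solution
with $V'=V_B$.
\item Every irreducible solution is equivalent to some $K_{B,M}$.
\item $K_{B,M}$ and $K_{B',M'}$ are equivalent if and only if some isomorphism of
$U$-comodule algebras $B\to B'$ carries $M$ to $M'$. The diagrams of $B$ and $B'$ then
coincide.
\end{enumerate}
\end{theo}

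Apart from irreducibility, the first statement is essentially known
\cite{Ko2,AV2,AV3}. We include a proof which covers the twisted affine types and
also identifies the boundary algebra. Its first half is the intertwiner method
of \cite{DMac}.

\begin{lemma}\label{scalar}
$K_B$ is a solution with $M=k$. Its boundary algebra is $B$.
\end{lemma}
\begin{bew}
Equation (\ref{re}) has to be checked only in affine type. Both sides are invertible
$B$-linear maps $V(y)\ot V(z)\to V_B(1/y)\ot V_B(1/z)$. We show that the source has only
scalar $B$-endomorphisms. For this we may assume that all $\ell(\alpha_i)=1$, because
a change of gradation amounts to a substitution $z\mapsto z^r$ and a diagonal
conjugation.

An endomorphism of a $U$-module which commutes with all $F_i$ is $U$-linear. Indeed,
its weights are antidominant, hence zero in affine type, and a vector of weight zero
killed by $F_i$ is killed by $E_i$. The same holds with $E_i$ and $F_i$ exchanged.
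On $V\ot V(u)$ the operators $E_i$ and $uF_i$ specialize at $u=0$ to $E_i\ot1$ and
$1\ot F_i$, whose commutant is $k$. A commutant can only grow under specialization, so
$V\ot V(u)$ has only scalar $U$-endomorphisms. On $V(y)\ot V(uy)$ the operator $yB_i$
specializes at $y=0$ to the action of $F_i$ on $V\ot V(u)$. The assertion follows.

So the two sides of (\ref{re}) differ by a scalar $\zeta$. They have the same
determinant, since $(\psi\ot\psi)R=R_{21}$. Thus $\zeta$ is a root of unity, and
$b_{V_B(1/y)}K_B(y)=\zeta K_B(y)b_{V(y)}$ for each coefficient $b$ of $\KK_B$. In bases
ordered as in lemma \ref{gauss}, the first nonzero entry of the first column of
$\KK_B(0)$ is a multiple of some $t_\lambda$. The eigenvalues of $t_\lambda$ are powers
of $q$. Hence $\zeta=1$.

The boundary algebra $\cB$ contains the right coideal $B$. For every weight $\mu$ of $V$,
the block of $K_B(0)$ from weight $\mu$ to weight $-w_X\tau\mu$ is nonzero. So
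$t_\lambda\in\cB$ only if $\lambda$ is fixed by $-w_X\tau$. Therefore $\cB^0=B^0$, and
proposition \ref{diagram} returns the given set $X$. Thus $\cB^+=B^+$, and $\cB=B$ by
proposition \ref{gens}.
\end{bew}

\begin{lemma}\label{unique}
Let $\KK\in(B\ot\Hom(V,V'))[[z]]$ be invertible. Assume that it satisfies (\ref{kcop}) and
(\ref{kint}) for the comodule algebra $B$. Then $\KK=Z\,\KK_B$ for an invertible
$Z\in\Hom_U(V_B,V')[[z]]$.
\end{lemma}
\begin{bew}
Put $K':=(\varepsilon\ot\id)\KK$. Applying $\varepsilon$ to the first factor of the two
equations shows that $\KK=L^+K'L^-$ and that $K'$ is $B$-linear. So $Z:=K'K_B^{-1}$ is
$B$-linear, and
\[\KK\,\KK_B^{-1}=L^+Z(L^+)^{-1}\]
has coefficients in $B\cap U^+=N_X^+B^0$. Its part of degree zero is
$\sum t_{\nu-\mu}\ot Z_{\nu\mu}$. Hence $Z_{\nu\mu}\neq0$ implies $\nu-\mu\in\ft$. It also
implies $\nu-\mu\perp\ft$, since $Z$ commutes with $B^0$. Thus $Z$ preserves weights.

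For $i\notin X$ the part of degree $\alpha_i$ must vanish, which says that $Z$ commutes
with $F_i$. For $i\in X$ this holds because $F_i\in B$. A map which preserves weights and
commutes with all $F_i$ is $U$-linear. In particular it commutes with $L^+$.
\end{bew}

We can now prove theorem \ref{main}.

\begin{bew}
1. The coefficients of $\KK_B^{\pm1}$ lie in $B$ by lemmas \ref{dress} and \ref{scalar}. Put
$\iota:=(\rho\ot\id)\Delta:B\to\cU$. By (\ref{kint}), $K_{B,M}$ intertwines $\iota(B)$.
By (\ref{kcop}) we have $L^+K_{B,M}L^-=\iota(\KK_B)$. These two facts give (\ref{re}).

To prove irreducibility, let $\cD\subset B$ be generated by $B^0$ and the coefficients of
$\KK_B^{\pm1}$. Apply proposition \ref{gens} to the solution $K_B$. For $j\in X$ we have
$b_j^+-x_j^+\in B\cap U^-=N_X^-B^0$. So the component of $b_j^+$ of $\ft$-weight
$\alpha_j$ is $x_j^+$. Hence $B^+\subset\cD$, and then $\cD=B$.

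The subspaces of $M$ of a given dimension which are stable under the coefficients of
$K_{B,M}$ form a projective variety. They are also stable under the coefficients of the
inverse. The Zariski closure of the divisible group $\{\rho(t_\lambda)\}$ is connected and
commutative, and it acts on this variety. If the variety is not empty, Borel's theorem
gives a fixed point, which is a $B$-submodule. So only $0$ and $M$ are stable, and the
solution is irreducible by Burnside's theorem.

2. Let $K$ be an irreducible solution and $\varphi:B\to\cB$ the isomorphism of proposition
\ref{iso}. Then $\rho\varphi$ makes $M$ a $B$-module. It is simple, because $\rho(\KK)=K$.
By lemma \ref{unique} we have $\varphi^{-1}(\KK)=Z\,\KK_B$. Hence $K=(1\ot Z)K_{B,M}$.

3. The map $\iota$ is a comodule algebra map from $B$ into the boundary algebra $\cB$ of
$K_{B,M}$. It is injective for the same reason as $\varphi$. It carries the elimination of
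lemma \ref{gauss} for $K_B$ to the one for $K_{B,M}$. So both solutions have the same
$\theta$, and hence the same $\ft$ and $X$. Propositions \ref{diagram} and \ref{gens} give
$\cB=\iota(B)$.

An equivalence of solutions conjugates the boundary algebras by $g\ot1$. It therefore
yields an isomorphism as required, and it preserves $\theta$, $X$ and $\tau$. Conversely,
by lemma \ref{unique} an isomorphism $B\to B'$ of comodule algebras sends $\KK_B$ to some
$Z\,\KK_{B'}$.
\end{bew}

\section{Application: Tensor representations and boundaries}\label{appsec}

Let $U$ be of finite type and let $V$ be simple and nontrivial. Consider the
representations of the braid groups of type B on the spaces $M\ot V^{\ot n}$ in which
$\sigma_i$, $i\geq1$, acts by the braiding of neighbouring copies of $V$, and $\sigma_0$ acts
by a fixed operator $K$ on $M\ot V$. Call such a family irreducible if $K$ is. Every
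family with $\dim M<\infty$ has a filtration, induced by one of $M$, with irreducible
quotients. If $V$ has highest weight $\lambda$, then $V_B$ has highest weight
$-w_0\tau\lambda$. Theorem \ref{main} gives the following.

\begin{kor}
Up to a scalar factor in $\sigma_0$, the irreducible families are those given by the
$K_{B,M}$ with $\tau\lambda=-w_0\lambda$. Each of them commutes with the action of $B$ on
$M\ot V^{\ot n}$.
\end{kor}

In the setting of \cite{HO}, $V$ is the vector representation of $U_q(so_{2m+1})$. Then
$\tau=\id$, and definition \ref{satdef} leaves the sets
\[X=\{r+1,\ldots,m\}\quad(0\leq r\leq m),\]
\[X=\{1,3,\ldots,r-1\}\cup\{r+1,\ldots,m\}\quad(2\leq r\leq m,\ r\mbox{ even}).\]
These two series account for all irreducible ways of adding a type B generator, with
finite dimensional $M$, to the tensor representations of the Birman-Wenzl algebras.
Tom Dieck's matrix belongs to $X=\emptyset$ and $\dim M=1$.

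There is also a statement which does not involve the choice of $V$. Let ${\cal O}_q(G)$ be
the reflection equation algebra of the simply connected group $G$. We realize it as
the right coideal subalgebra of $U$ spanned by the entries of the matrices $L^+L^-$ of
all modules (see \cite{KS}). These matrices are invertible over ${\cal O}_q(G)$.

\begin{kor}
Every finite dimensional simple ${\cal O}_q(G)$-module is the pullback of a simple
$B(X,\tau,c)$-module, with $\tau=-w_0$, along a comodule algebra map
${\cal O}_q(G)\to B(X,\tau,c)$.
\end{kor}
\begin{bew}
Let $V$ be a sum of all fundamental modules with pairwise distinct multiplicities. The
entries of its matrix $L^+L^-$ generate ${\cal O}_q(G)$. A simple module $\pi$ thus gives an
irreducible solution with $V'=V$. The map $(\pi\ot\id)\Delta$ sends $L^+L^-$ to $\KK$, so its
image lies in $\cB\cong B$. Its composite with $\rho$ is $\pi$. Finally, $V_B\cong V$ forces
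$\tau=-w_0$.
\end{bew}

Whenever the simple $B$-modules are known, the theorem becomes an explicit list. Take the
vector representation of $U_q(sl_N)$, $N\geq3$, and $V'=V^\ast$. Then $\tau=\id$, and $X$ is
empty or, for even $N$, the set of odd nodes. The finite dimensional simple modules of
the corresponding orthogonal and symplectic algebras were found in \cite{IK} and
\cite{Mo}. They exhaust the irreducible solutions of the transposed equation.

For an example with spectral parameter, take the six vertex model in the principal
gradation. Here $I_0=\emptyset$, so there are two diagrams. The algebra $B$ is the
$q$-Onsager algebra for $\tau=\id$ and its augmented version otherwise; see \cite{IT} for
their modules. Every irreducible integrable boundary with finitely many internal states
and invertible $K(0)$ comes from a simple module over one of these two algebras.

\end{document}
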